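# Quasi Radon–Nikodým compacta need not be continuous images of Radon–Nikodým compacta

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a quasi Radon–Nikodým compact space that is not a continuous image of any Radon–Nikodým (RN) compact space, nor of any weakly RN compact space. Consequently, a σ-Asplund generated Banach space need not embed into an Asplund generated space. The same construction answers four further questions about RN compacta. An RN compactum need not be a continuous image of a zero-dimensional RN compactum, and it need not embed into the probability measures on a scattered compactum. The union of two RN compacta need not be RN, and neither need the compact closed convex hull of an RN compactum.

## 1. Introduction

Compact spaces are Hausdorff and Banach spaces are real. We write $P(K)$ for the Radon probability measures on $K$ with the weak\* topology.

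A function $d:K\times K\to[0,\infty)$ *fragments* $K$ if every nonempty subset of $K$ has nonempty relatively open subsets of arbitrarily small $d$-diameter. We consider three classes of compact spaces.

- $K$ is *Radon–Nikodým* (RN) if it is homeomorphic to a weak\* compact subset of the dual of an Asplund space. Equivalently, $K$ is fragmented by a lower semicontinuous (lsc) metric (Namioka [15]).
- $K$ is *quasi-RN* if it is fragmented by a symmetric lsc function that vanishes exactly on the diagonal (Arvanitakis [1]).
- $K$ is *weakly RN* (WRN) if it is homeomorphic to a weak\* compact subset of the dual of a space not containing $\ell_1$ (Glasner and Megrelishvili [11]). Every RN compactum is WRN.

### Previous results

Namioka asked whether continuous images of RN compacta are RN. Three classes containing these images were introduced to study the problem, by Arvanitakis, by Fabian, Heisler and Matoušková [9], and by Reznichenko. All three coincide with the quasi-RN class [2, 16].

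A quasi-RN compactum is RN if it is almost totally disconnected [1], has weight less than $\mathfrak b$ [2], or is linearly ordered [3]. For linearly ordered compacta even fragmentability suffices [6], which answers a question in [3]. Matoušková and Stegall [14] proved that a union of two RN compacta is RN under additional hypotheses, for example when the intersection is metrizable, scattered or $G_\delta$.

Avilés and Koszmider [5] solved Namioka's problem by constructing a zero-dimensional RN compactum with a non-RN continuous image. Martínez-Cervantes [13] made the image non-WRN. Martínez-Celis and Morawski [12] obtained an example of weight $\aleph_1$ from a parametrized diamond.

These examples leave open whether the quasi-RN property *characterizes* continuous images of RN compacta. This is one of five structural questions listed at the end of the introduction of [5]; see also [4].

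1. Is every quasi-RN compactum a continuous image of an RN compactum?
2. Is every RN compactum a continuous image of a zero-dimensional RN compactum?
3. Does every RN compactum embed into $P(S)$ for some scattered compact $S$?
4. Is the union of two RN compacta RN?
5. Is the closed convex hull of an RN compactum RN, when it is compact?

To our knowledge all five have remained open. We answer all five negatively.

### New results

A bounded set in a Banach space is *weakly precompact* if each sequence in it has a weakly Cauchy subsequence. A Banach space is *weakly precompactly generated* (WPG) if it is the closed linear span of such a set. Every Asplund generated space is WPG.

**Theorem A.** *There is a quasi-RN compactum $K$ such that $C(K)$ is not isomorphic to a subspace of any WPG space. In particular, $K$ is not a continuous image of an RN compactum, or even of a WRN compactum.*

The space $C(K)$ is σ-Asplund generated whenever $K$ is quasi-RN [10]. Theorem A therefore gives a σ-Asplund generated space that embeds into no Asplund generated space.

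**Theorem B.** *There is an RN compactum $K$ with the following properties.*

*(i) $K$ is not a continuous image of a zero-dimensional RN compactum.*

*(ii) If $Z$ is a Banach space and $K$ embeds homeomorphically into $(Z^*,w^*)$, then $Z^*$ contains a linear isometric copy of the Euclidean plane. In particular, $K$ does not embed into $P(S)$ for any scattered compact $S$.*

**Theorem C.** *There is a compactum that is the union of two closed RN subspaces and is not WRN. There is an RN compact subset of a locally convex space whose closed convex hull is compact and not WRN.*

Theorem B also has a consequence for the complemented subspace problem.

**Corollary D.** *There is a complemented subspace of a real $C(K)$-space that is not isomorphic to any real $L_1$-predual.*

Here an $L_1$-predual is a space whose dual is isometric to some $L_1(\mu)$. The first complemented subspace of a $C(K)$-space not isomorphic to a $C(K)$-space was found by Plebanek and Salguero-Alarcón [17]. Their space is an $L_1$-predual.

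All our compacta are constructed in ZFC and have weight at most $\mathfrak c$. We do not address the question in [5] about the least possible weight of a counterexample to Namioka's problem.

### Method

From [5] we take the idea of replacing the points of a scattered space by metric compacta, glued by maps that anticipate every possible metric. The recursion in Lemma 3 is a version of the technique of van Douwen [8] and Ciesielski and Pol [7], also used in [5].

The obstruction in [5] is the triangle inequality, which does not pass to continuous images. Theorem A uses a weaker property that does pass (Lemma 6). Roughly, if two parametrized Cantor sets are pointwise close, then one digit of the parameter can be changed on one side at arbitrarily small cost.

Each level of our space turns such a change into one step along $\{0,1,\dots,n\}$. After $n$ levels the endpoints $0$ and $n$ are forced to be close. A final level rescales these sets into $[0,1]$, and this gives the contradiction. Each individual Cantor set sees only one step, of length $1/n$, and this keeps the space quasi-RN.

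## 2. Two standard facts

**Lemma 1.** *If $L$ is WRN, then $C(L)$ is WPG.*

*Proof.* We may assume $L\subset B_{Y^*}$, where $Y$ does not contain $\ell_1$. Let $H_0=\{y|_L:y\in B_Y\}\cup\{1\}$. By Rosenthal's $\ell_1$-theorem [18], every sequence in $H_0$ has a pointwise convergent subsequence. The same then holds for
$$H=\{n^{-1}f_1\cdots f_n:\ n\ge1,\ f_1,\dots,f_n\in H_0\}.$$
So $H$ is weakly precompact by dominated convergence. Its span is dense by the Stone–Weierstrass theorem. ∎

**Lemma 2.** *Let $\mathcal F$ be a uniformly bounded family of measurable functions on a probability space $(\Omega,m)$. Suppose every sequence in $\mathcal F$ has a pointwise convergent subsequence. If $(\chi_j)$ is orthonormal in $L_2(m)$, then $\sup_{f\in\mathcal F}|\int f\chi_j\,dm|\to0$.*

*Proof.* By dominated convergence, $\mathcal F$ is relatively norm compact in $L_2(m)$. A weakly null sequence converges to zero uniformly on such a set. ∎

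If $H\subset Z$ is bounded and has dense span, we put
$$|u|_H=\sup_{h\in H}|u(h)|\qquad(u\in Z^*).$$
This is a weak\* lsc norm on $Z^*$.

## 3. The general construction

Let $\mathbb N=\{0,1,\dots\}$. We use two copies of the Cantor set $\{0,1\}^{\mathbb N}$: a base $X$ and a fibre $\mathbb D$. On either copy, $\lambda$ is the fair coin measure, and $\Delta(s,t)=\min\{j:s(j)\ne t(j)\}$ for $s\neq t$. We give $\mathbb D$ the metric $d_{\mathbb D}(s,t)=2^{-\Delta(s,t)}$. For $a\in\{0,1\}$, let $\lambda_{j,a}$ be $\lambda$ conditioned on $\{t:t(j)=a\}$.

For $Y\subset X$, let $Y'$ be the set of accumulation points of $Y$. It is closed, and $Y\setminus Y'$ is countable.

### 3.1. Guessing

**Lemma 3.** *Let $\Lambda$ be a nonempty set with $|\Lambda|\le\mathfrak c$. There exist a well-ordering $\prec$ of $X$, a labelling $\ell:X\to\Lambda$, sets $I_x\subset\mathbb N$ for $x\in X$, and points $x[n]\prec x$ for $n\in I_x$, such that $n\mapsto\Delta(x,x[n])$ is strictly increasing and the following holds.*

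**(G)** *Let $(Y_n)_{n\in\mathbb N}$ be subsets of $X$, let $a\in\Lambda$, and let $F\subset X$ be closed and uncountable. Then there are uncountably many $x\in F$ such that $\ell(x)=a$ and, for every $n$,*
$$x\in Y_n'\quad\Longrightarrow\quad n\in I_x\ \text{ and }\ x[n]\in Y_n .$$

*Proof.* Let $\prec$ have order type $\mathfrak c$. There are $\mathfrak c$ triples $((D_n)_n,a,F)$ with each $D_n\subset X$ countable, $a\in\Lambda$, and $F$ closed and uncountable. List them in type $\mathfrak c$, each one $\mathfrak c$ times.

At a stage listing $((D_n)_n,a,F)$, choose a point $x\in F$ that has not been chosen before and is $\prec$-above all points of $\bigcup_nD_n$. This is possible because $|F|=\mathfrak c$ and $\operatorname{cf}\mathfrak c>\omega$. Put $\ell(x)=a$ and $I_x=\{n:x\in D_n'\}$. For $n\in I_x$, successively choose $x[n]\in D_n$ so that $\Delta(x,x[n])$ increases strictly. Points that are never chosen get an arbitrary label and $I_x=\emptyset$.

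Given $(Y_n)$, take countable dense sets $D_n\subset Y_n$. Then $D_n'=Y_n'$, and (G) follows. ∎

In particular, each label occurs uncountably often in each uncountable closed subset of $X$.

### 3.2. The compact space of a system

Fix data as in Lemma 3. A *system* assigns to each $x\in X$:

- a nonempty compact metric space $(M_x,d_x)$ of diameter at most $1$;
- a set $N_x\subset I_x$;
- continuous maps $g_{x,n}:M_{x[n]}\to M_x$ for $n\in N_x$.

Let $E$ be the disjoint union of the *fibres* $M_x$. We write its points as $(x,z)$ with $z\in M_x$, and put $p(x,z)=x$. For $n\in N_x$ let
$$W_{x,n}=\{y\in X\setminus\{x\}:\Delta(x,y)=\Delta(x,x[n])\}.$$
For fixed $x$ these sets are clopen and pairwise disjoint, and $x[n]\in W_{x,n}$. Every neighbourhood of $x$ contains all but finitely many of them.

By recursion on $\prec$, define $E_x\subset E$ and $r_x:E_x\to M_x$ as follows. Put
$$E_x=M_x\cup\bigcup_{n\in N_x}\big(E_{x[n]}\cap p^{-1}(W_{x,n})\big).$$
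Let $r_x$ be the identity on $M_x$, and let $r_x=g_{x,n}\circ r_{x[n]}$ on the $n$-th set of the union.

The set $E_x$ is a union of fibres, and $V_x=p(E_x)$ consists of points $y\preceq x$. For $y\in V_x$, let $r_{xy}:M_y\to M_x$ be the restriction of $r_x$. It is a finite composition of maps of the system, so it is continuous.

We claim that for every $y\in V_x$ there is a clopen set $W\ni y$ such that
$$E_x\cap p^{-1}(W)=E_y\cap p^{-1}(W),\quad\text{and}\quad r_x=r_{xy}\circ r_y\ \text{ on this set.}\tag{1}$$
This is trivial for $y=x$. Otherwise $y\in V_{x[n]}\cap W_{x,n}$ for some $n\in N_x$. By induction there is a suitable set for the pair $x[n],y$, and we intersect it with $W_{x,n}$.

For $W\subset X$ clopen and $O\subset M_x$ open, put
$$U(x,W,O)=p^{-1}(W)\cap r_x^{-1}(O).$$
By (1), if such a set contains $(y,z)$, then it contains a set $U(y,W_1,O_1)$ with $y\in W_1$ and $z\in O_1$. Hence these sets form a base of a topology on $E$, and the sets $U(y,W_1,O_1)$ with $y\in W_1$, $z\in O_1$ form a neighbourhood base at $(y,z)$.

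In this topology $p$ is continuous, each $E_x$ is open, each $r_x$ is continuous, and each fibre carries its original topology. The space $E$ is Hausdorff, since $p$ separates different fibres and $r_x$ separates the points of $M_x$.

Each $E_x$ is compact, by induction on $x$. Indeed, take an open cover of $E_x$. Finitely many sets $U(x,W_i,O_i)$ with $x\in W_i$, each inside a member of the cover, cover $M_x$. They then cover $E_x\cap p^{-1}(W)$, where $W=\bigcap_i W_i$. The rest of $E_x$ is a union of finitely many sets $E_{x[n]}\cap p^{-1}(W_{x,n}\setminus W)$, which are compact by the inductive hypothesis.

So $E$ is locally compact. The *space of the system* is its one-point compactification $K=E\cup\{\infty\}$. It has weight at most $\mathfrak c$.

The description of neighbourhoods gives a convergence rule. If $n_k\in N_x$, $n_k\to\infty$ and $z_k\in M_{x[n_k]}$, then
$$g_{x,n_k}(z_k)\to z\ \text{ in }M_x\quad\Longrightarrow\quad (x[n_k],z_k)\to(x,z)\ \text{ in }K.\tag{2}$$

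### 3.3. Fragmentability

Regard $\{\infty\}$ as one more fibre. Define a metric $d$ on $K$ by letting $d=d_x$ on $M_x$, and $d=1$ between different fibres.

**Lemma 4.** *(a) The metric $d$ fragments $K$.*

*(b) Let $X_0\subset X$ be such that $K_0=p^{-1}(X_0)\cup\{\infty\}$ is closed. If $r_{xy}$ is $1$-Lipschitz for all $x\in X_0$ and $y\in X_0\cap V_x$, then $K_0$ is RN.*

*(c) Suppose that for all $x\in X$ and $\varepsilon>0$ there is $\eta>0$ such that*
$$y\in V_x,\quad d_y(z,z')<\eta\quad\Longrightarrow\quad d_x(r_{xy}z,r_{xy}z')\le\varepsilon .$$
*Then $K$ is quasi-RN.*

*Proof.* (a) It suffices to consider sets $A\subset K$ that meet $E$. Let $x$ be the $\prec$-least point of $p(A\cap E)$. Then $A\cap E_x\subset M_x$. If $O$ is a small open ball of $M_x$ centred at a point of $A$, then $A\cap r_x^{-1}(O)$ is nonempty, relatively open and of small diameter.

For the other parts, note that two points in different fibres have neighbourhoods $U,U'$ with $d=1$ on $U\times U'$. For two points of $E$, use preimages under $p$ of disjoint clopen sets. For $(x,z)$ and $\infty$, use $E_x$ and its complement. So only pairs in one fibre $M_x$ need attention.

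(b) Let $x\in X_0$. For $e,e'\in E_x\cap K_0$ we have $d(e,e')\ge d_x(r_xe,r_xe')$, with equality on $M_x\times M_x$. The right side is continuous. Hence $d$ is lsc on $K_0\times K_0$.

(c) Let $z\ne z'$ in $M_x$, and put $\varepsilon=d_x(z,z')/3$. Let $O,O'$ be the open $\varepsilon$-balls about $z,z'$. Then $r_x^{-1}(O)$ and $r_x^{-1}(O')$ are at $d$-distance at least $\min(\eta,1)$.

Thus any two distinct points of $K$ have neighbourhoods at positive distance. The function
$$q(e,e')=\sup\{\operatorname{dist}_d(U,U'):U\ni e,\ U'\ni e'\text{ open}\}$$
is symmetric and lsc, and it vanishes exactly on the diagonal. Since $q\le d$, it fragments $K$. ∎

## 4. Proof of Theorem A

### 4.1. The space

Apply Lemma 3 with $\Lambda=\{*\}\cup\bigcup_{k\ge0}\mathbb N^k$. Fix a dense sequence $(s_n)$ in $\mathbb D$. Every point of $\mathbb D$ is the limit of a subsequence of it.

If $\ell(x)\in\mathbb N^k$, let
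$$M_x=\{0,\dots,k\}\times\mathbb D.$$
The distance between $(i,t)$ and $(i',t')$ is $1$ if $i\ne i'$, and $d_{\mathbb D}(t,t')$ if $i=i'$. If $\ell(x)=*$, let $M_x=[0,1]$ with the usual metric.

The maps are as follows.

- If $\ell(x)$ is the empty sequence, let $N_x=\emptyset$.
- If $\ell(x)=\sigma^\frown j$, let $N_x=\{n\in I_x:\ell(x[n])=\sigma\}$ and
$$g_{x,n}(i,t)=(i+t(j),\,s_n).$$
- If $\ell(x)=*$, let $N_x=\{n\in I_x:n\ge1,\ \ell(x[n])\in\mathbb N^n\}$ and
$$g_{x,n}(i,t)=i/n.$$

Let $K$ be the space of this system.

**Lemma 5.** *$K$ is quasi-RN.*

*Proof.* We verify the condition of Lemma 4(c). Fix $x$ and $\varepsilon>0$. If $\ell(x)$ is empty, then $V_x=\{x\}$ and $\eta=\varepsilon$ works.

Suppose $\ell(x)=(j_0,\dots,j_{k-1})$ with $k\ge1$, and let $y\in V_x\setminus\{x\}$. Then $\ell(y)=(j_0,\dots,j_{m-1})$ for some $m<k$. The first map in the composition $r_{xy}$ makes the second coordinate constant. Therefore
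$$r_{xy}(i,t)=(i+t(j_m)+b,\ s),\tag{3}$$
where $b$ and $s$ do not depend on $(i,t)$. Put $\eta_x=2^{-\max(j_0,\dots,j_{k-1})}$. By (3), $d_y(z,z')<\eta_x$ implies $r_{xy}z=r_{xy}z'$. So $\eta=\min(\varepsilon,\eta_x)$ works.

Suppose $\ell(x)=*$, and let $y\in V_x\setminus\{x\}$. Take $n\in N_x$ with $y\in V_{x[n]}\cap W_{x,n}$. By (3), $r_{xy}(i,t)$ is either $i/n$ or $(i+t(j)+b)/n$, where $j$ is a term of $\ell(x[n])$ and $b$ is constant. Hence $d_y(z,z')<1$ implies $|r_{xy}z-r_{xy}z'|\le1/n$. Also, $d_y(z,z')<\eta_{x[n]}$ implies $r_{xy}z=r_{xy}z'$. So we may take
$$\eta=\min\big(\{1,\varepsilon\}\cup\{\eta_{x[n]}:n\in N_x,\ n\le1/\varepsilon\}\big).\qquad∎$$

### 4.2. The obstruction

Suppose, towards a contradiction, that $T:C(K)\to Z$ is an isomorphic embedding, and that $H\subset Z$ is weakly precompact with dense span. By the Hahn–Banach theorem there is a closed ball $B\subset Z^*$, centred at $0$, with $P(K)\subset T^*(B)$. Give $B$ the weak\* topology.

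For $\mu,\nu\in P(K)$ and $r>0$, write $\mu\sim_r\nu$ if there are $u,v\in B$ with
$$T^*u=\mu,\qquad T^*v=\nu,\qquad |u-v|_H\le r.$$
These relations are reflexive and increase with $r$. Since $B$ is compact and $|\cdot|_H$ is an lsc norm, we have:

- **(R1)** Each relation $\sim_r$ is closed in $P(K)\times P(K)$.
- **(R2)** If $\mu\sim_r\nu$ for all $r>0$, then $\mu=\nu$.

For (R2), note that the compact sets of witnesses $(u,v)$ are nested, and a pair in their intersection has $u=v$.

We identify points of $K$ with their Dirac measures.

**Lemma 6.** *Let $\varphi,\psi:\mathbb D\to K$ be continuous, with $\varphi(t)\sim_r\psi(t)$ for all $t$. Then for each $\varepsilon>0$ there is $j$ such that*
$$\varphi_*\lambda_{j,0}\ \sim_{r+\varepsilon}\ \psi_*\lambda_{j,1}.$$

*Proof.* The set
$$Q=\{(t,u,v)\in\mathbb D\times B\times B:\ T^*u=\delta_{\varphi(t)},\ T^*v=\delta_{\psi(t)},\ |u-v|_H\le r\}$$
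is compact and projects onto $\mathbb D$. Hence there is $m\in P(Q)$ whose first marginal is $\lambda$. The functions $\chi_j(t,u,v)=(-1)^{t(j)}$ are orthonormal in $L_2(m)$. Define the weak\* integrals
$$u_j=\int_Q(1+\chi_j)\,u\,dm,\qquad v_j=\int_Q(1-\chi_j)\,v\,dm .$$
The functions $1\pm\chi_j$ are probability densities, so $u_j,v_j\in B$. Moreover, $T^*u_j=\varphi_*\lambda_{j,0}$ and $T^*v_j=\psi_*\lambda_{j,1}$. For $h\in H$,
$$(u_j-v_j)(h)=\int_Q(u-v)(h)\,dm+\int_Q\chi_j\cdot(u+v)(h)\,dm .$$
The first term has absolute value at most $r$. Since $H$ is weakly precompact, Lemma 2 applies to the functions $(t,u,v)\mapsto(u+v)(h)$, $h\in H$. So the second term tends to $0$ uniformly in $h\in H$. ∎

Call $x\in X$ *$(k,r)$-good* if $\ell(x)\in\mathbb N^k$ and
$$(x,0,t)\sim_r(x,k,t)\qquad\text{for all }t\in\mathbb D.$$

**Lemma 7.** *For all $k\ge0$ and $r>0$, every nonempty clopen set $W\subset X$ contains uncountably many $(k,r)$-good points.*

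*Proof.* We use induction on $k$. Every point labelled by the empty sequence is $(0,r)$-good, which settles the case $k=0$.

Assume the statement for $k$, and fix $r$ and $W$. For $y$ with $\ell(y)\in\mathbb N^k$, put $\varphi_y(t)=(y,0,t)$ and $\psi_y(t)=(y,k,t)$. Apply Lemma 6, with $\varepsilon=r/2$, to each of the uncountably many $(k,r/2)$-good points of $W$. There are only countably many possible labels and indices $j$. So there are $\sigma\in\mathbb N^k$, $j\in\mathbb N$ and an uncountable set $Y\subset W$ such that
$$\ell(y)=\sigma\quad\text{and}\quad(\varphi_y)_*\lambda_{j,0}\sim_r(\psi_y)_*\lambda_{j,1}\qquad\text{for all }y\in Y.\tag{4}$$

Apply (G) with all $Y_n=Y$, the label $\sigma^\frown j$, and $F=Y'\subset W$. We get uncountably many $x\in W$ with $\ell(x)=\sigma^\frown j$, $N_x=\mathbb N$, and $x[n]\in Y$ for all $n$. We show that each such $x$ is $(k+1,r)$-good.

Fix $s\in\mathbb D$, and choose $n_i\to\infty$ with $s_{n_i}\to s$. Put $y_i=x[n_i]$. By (2),
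$$\varphi_{y_i}(t)\to(x,0,s)\quad\text{if }t(j)=0,\qquad\qquad \psi_{y_i}(t)\to(x,k+1,s)\quad\text{if }t(j)=1.$$
By dominated convergence,
$$(\varphi_{y_i})_*\lambda_{j,0}\to\delta_{(x,0,s)},\qquad(\psi_{y_i})_*\lambda_{j,1}\to\delta_{(x,k+1,s)}$$
in $P(K)$. Now (4) and (R1) give $(x,0,s)\sim_r(x,k+1,s)$. ∎

We can now finish the proof. Put $Y_0=\emptyset$, and for $n\ge1$ let $Y_n$ be the set of $(n,1/n)$-good points. By Lemma 7, $Y_n'=X$ for $n\ge1$. By (G), there is $x$ with $\ell(x)=*$ such that $n\in N_x$ and $x[n]\in Y_n$ for all $n\ge1$.

Fix $t\in\mathbb D$. Then $(x[n],0,t)\sim_{1/n}(x[n],n,t)$. By (2),
$$(x[n],0,t)\to(x,0)\qquad\text{and}\qquad(x[n],n,t)\to(x,1).$$
By (R1), $(x,0)\sim_r(x,1)$ for every $r>0$. This contradicts (R2).

Thus $C(K)$ embeds into no WPG space. If $K$ were a continuous image of a WRN compactum $L$, then $C(K)$ would embed into $C(L)$, which is WPG by Lemma 1. Together with Lemma 5, this proves Theorem A. ∎

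## 5. Proofs of Theorem B and Corollary D

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with arc length normalized to have diameter $1$. Choose a sequence $(i_n,\theta_n)$ in $\mathbb N\times\mathbb T$ such that $\{\theta_n:i_n=i\}$ is dense for every $i$. Apply Lemma 3 with a single label, and put
$$M_x=\mathbb T,\qquad N_x=I_x,\qquad g_{x,n}(t)=t+\theta_n .$$
Let $K$ be the space of this system. Every $r_{xy}$ is a rotation, so $K$ is RN by Lemma 4(b).

The next lemma lets us make countably many closed conditions rotation invariant on a single fibre.

**Lemma 8.** *For every countable family $\mathcal Y$ of subsets of $X$ there is $x\in X$ with the following property. If $x\in Y\in\mathcal Y$ and $\theta\in\mathbb T$, then there is a sequence $(y_k)$ in $Y$ such that $(y_k,t_k)\to(x,t+\theta)$ whenever $t_k\to t$ in $\mathbb T$.*

*Proof.* Write $\mathcal Y=\{A_i:i\in\mathbb N\}$. Apply (G) with $Y_n=A_{i_n}$ and $F=X$. Choose one of the resulting points $x$ outside the countable set $\bigcup_i(A_i\setminus A_i')$.

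If $x\in A_i$, then $x\in A_i'$. So $x[n]$ is defined and belongs to $A_i$ whenever $i_n=i$. Choose $n_k\to\infty$ with $i_{n_k}=i$ and $\theta_{n_k}\to\theta$. By (2), $y_k=x[n_k]$ works. ∎

### Proof of Theorem B(i)

Suppose $\pi:L\to K$ is a continuous surjection, where $L$ is a zero-dimensional compactum fragmented by an lsc metric $\rho$.

For $m\ge1$, write $z\equiv_m z'$ if $z$ and $z'$ are not separated by any clopen set $C\subset L$ with $\operatorname{dist}_\rho(C,L\setminus C)\ge1/m$. These are closed equivalence relations, and they decrease with $m$. Also, $\rho(z,z')<1/m$ implies $z\equiv_m z'$.

Since $\rho$ is lsc, disjoint compact sets are at positive $\rho$-distance. As $L$ is zero-dimensional, the intersection of the relations $\equiv_m$ is equality. By compactness, the closed sets
$$R_m=\{(\pi z,\pi z'):z\equiv_m z'\}\subset K\times K$$
therefore intersect in the diagonal.

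For $y\in X$, let $R_m^y\subset\mathbb T^2$ be the restriction of $R_m$ to $M_y$. Apply Lemma 8 to the sets
$$\{y:R_m^y\cap O\ne\emptyset\},$$
where $m\ge1$ and $O$ runs through a countable base of $\mathbb T^2$. Let $x$ be the resulting point. We show that $R_m^x=\mathbb T^2$ for every $m$, which is a contradiction.

Fix $m$ and $\theta$. If $R^x_m$ meets a basic set $O$, then Lemma 8, compactness of $\overline O$ and closedness of $R_m$ show that $R^x_m$ meets $\overline O+(\theta,\theta)$. Shrinking $O$ to any given point of $R_m^x$, we get $R^x_m+(\theta,\theta)\subset R^x_m$. Hence
$$R^x_m=\{(t,t+a):t\in\mathbb T,\ a\in A\}$$
for a closed set $A\subset\mathbb T$ containing $0$. Since $\mathbb T$ is connected, it suffices to show that $A$ is open.

Identify $M_x$ with $\mathbb T$, and fix $a\in A$. The closed set
$$G=\{z\in\pi^{-1}(M_x):\ \pi z'=\pi z+a\ \text{ for some }z'\equiv_m z\}$$
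is mapped onto $M_x$. By Zorn's lemma and compactness, there is a minimal closed set $G_0\subset G$ that is mapped onto $M_x$. Choose a nonempty relatively open set $U\subset G_0$ of $\rho$-diameter less than $1/m$. By minimality,
$$J=M_x\setminus\pi(G_0\setminus U)$$
is a nonempty open subset of $M_x$. It is contained in $\pi(U)$.

Let $t,t'\in J$. Choose $z,w\in U$ with $\pi z=t$ and $\pi w=t'$, and then $w'\equiv_m w$ with $\pi w'=t'+a$. Since $z\equiv_m w\equiv_m w'$, we get $a+t'-t\in A$. So $A$ contains the neighbourhood $a+(J-J)$ of $a$. ∎

### Proof of Theorem B(ii)

Let $\Phi:K\to(Z^*,w^*)$ be continuous and injective. Its range is norm bounded. For $y\in X$, $m\ge1$ and $\theta\in\mathbb T$, define the weak\* integral
$$w_{y,m}(\theta)=\int_{\mathbb T}\cos(mt)\,\Phi(y,t+\theta)\,dt=\cos(m\theta)\,\alpha_{y,m}+\sin(m\theta)\,\beta_{y,m},$$
where
$$\alpha_{y,m}=\int_{\mathbb T}\cos(mt)\Phi(y,t)\,dt,\qquad \beta_{y,m}=\int_{\mathbb T}\sin(mt)\Phi(y,t)\,dt.$$

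Apply Lemma 8 to the sets $\{y:\|w_{y,m}(\tau)\|<q\}$, where $m\ge1$, $q$ is rational, and $\tau$ runs through a countable dense subset of $\mathbb T$. Let $x$ be the resulting point.

Suppose $\|w_{x,m}(\tau)\|<q$, and let $\theta\in\mathbb T$. Lemma 8 and dominated convergence give points $y_k$ with $\|w_{y_k,m}(\tau)\|<q$ and $w_{y_k,m}(\tau)\to w_{x,m}(\tau+\theta)$ weak\*. Hence $\|w_{x,m}(\tau+\theta)\|\le q$. So the continuous function $\theta\mapsto\|w_{x,m}(\theta)\|$ attains its maximum on a dense set. It is therefore a constant $c_m$.

The map $\Phi(x,\cdot)$ is not constant. By uniqueness of Fourier coefficients, $c_m>0$ for some $m\ge1$. For this $m$,
$$\|a\,\alpha_{x,m}+b\,\beta_{x,m}\|=c_m\sqrt{a^2+b^2}\qquad(a,b\in\mathbb R).$$
Thus $Z^*$ contains a Euclidean plane.

No real space $\ell_1(\Gamma)$ contains such a plane. Otherwise, choose a coordinate $\gamma$ that does not vanish on the plane, and an orthonormal basis $v,w$ of the plane with $v_\gamma=0$. Then $w_\gamma\ne0$, and
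$$2\sqrt{1+\varepsilon^2}=\|v+\varepsilon w\|_1+\|v-\varepsilon w\|_1\ge2+2\varepsilon|w_\gamma|,$$
which fails for small $\varepsilon>0$. Since $C(S)^*=\ell_1(S)$ for scattered compact $S$, the last assertion of (ii) follows. ∎

### Proof of Corollary D

Let $\mathbb T$ act on $K$ by $\theta\cdot(x,t)=(x,t+\theta)$, fixing $\infty$. The action is jointly continuous, because it preserves the fibres and commutes with each $r_x$. The operator
$$f\mapsto\Big(e\mapsto\frac1{2\pi}\int_{\mathbb T}\exp(-i\theta)f(\theta\cdot e)\,d\theta\Big)$$
is a bounded projection of $C(K,\mathbb C)$ onto
$$\mathcal A=\{f\in C(K,\mathbb C):f(\infty)=0,\ f(x,t)=\exp(it)f(x,0)\text{ for all }x,t\}.$$
Regard both as real spaces. Then $C(K,\mathbb C)$ is isomorphic to $C(K\times\{0,1\})$, so $\mathcal A$ is isomorphic to a complemented subspace of the latter.

For $W$ clopen, let $f_{x,W}$ equal $\exp(ir_x)$ on the compact open set $E_x\cap p^{-1}(W)$, and $0$ elsewhere. These functions belong to $\mathcal A$ and separate the points of $K$. Since $i\mathcal A=\mathcal A$, the functionals $f\mapsto\operatorname{Re}f(e)$, $e\in K$, form a copy of $K$ in $(\mathcal A^*,w^*)$.

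Every Radon measure on $K$ is carried by countably many fibres. Otherwise there would be a nonzero positive Radon measure vanishing on all fibres. But by the proof of Lemma 4(a), its support would have a nonempty relatively open subset inside one fibre, which is impossible.

Hence each element of $\mathcal A^*$ has the form $f\mapsto\operatorname{Re}\sum_xa_xf(x,0)$ with $(a_x)\in\ell_1(X,\mathbb C)$. Its norm is $\sum_x|a_x|$, as one sees by testing on finite sums of unimodular multiples of functions $f_{x,W}$ with disjoint sets $W$. So $\mathcal A^*$ has the Schur property.

Suppose $\mathcal A$ is isomorphic to a space $Z$ with $Z^*$ isometric to $L_1(\mu)$. An $L_1$-space with the Schur property is purely atomic, so $Z^*$ is isometric to some $\ell_1(\Gamma)$. But $K$ embeds into $(Z^*,w^*)$, so $Z^*$ contains a Euclidean plane by Theorem B(ii). We have just seen that this is impossible. ∎

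## 6. Proof of Theorem C

We use the chain argument of [5], but divide the links of each chain between two subspaces.

Apply Lemma 3 with $\Lambda=\{0,1\}\cup\mathbb N^{\mathbb N}$. Let $(m_n,a_n)_{n\in\mathbb N}$ list all pairs of integers $(m,a)$ with $m\ge1$ and $0\le a<4^m$, each infinitely often. Define a system as follows.

- If $\ell(x)\in\{0,1\}$, let $M_x=\mathbb D$ and $N_x=\emptyset$.
- If $\ell(x)=h\in\mathbb N^{\mathbb N}$, let $M_x=[0,1]$, $N_x=\{n\in I_x:\ell(x[n])=a_n\bmod 2\}$, and
$$g_{x,n}(t)=4^{-m_n}\big(a_n+t(h(m_n))\big).$$

Let $K$ be the space of this system. Its topology does not depend on the choice of compatible metrics on the fibres. The fibres labelled $0$ or $1$ are open. For $i\in\{0,1\}$, let $K_i$ be $K$ with the fibres labelled $1-i$ removed. Then $K_0$ and $K_1$ are closed, and $K=K_0\cup K_1$.

**Each $K_i$ is RN.** Fix $i$. For $h\in\mathbb N^{\mathbb N}$, let $\mu_h$ be the distribution of $\sum_{m\ge1}\xi_m4^{-m}$, where the digits $\xi_m\in\{0,1,2,3\}$ are independent. Each of the two values of parity $i$ has probability $2^{-h(m)-2}$, and each of the other two has probability $\frac12-2^{-h(m)-2}$.

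All these probabilities lie in $(0,\frac12)$, so $\mu_h$ is atomless and has full support. For $x$ with $\ell(x)=h$, we may therefore give $M_x$ the compatible metric $d_x(s,s')=\mu_h([s,s'])$ for $s\le s'$. The Cantor fibres keep the metric $d_{\mathbb D}$.

If $a$ has parity $i$, then so does its last digit in base $4$. Hence
$$\mu_h\big([a4^{-m},(a+1)4^{-m}]\big)\le2^{-h(m)}.$$
On the other hand, $t(h(m))\ne t'(h(m))$ implies $d_{\mathbb D}(t,t')\ge2^{-h(m)}$. So $g_{x,n}$ is $1$-Lipschitz whenever $\ell(x[n])=i$. In this system, each $r_{xy}$ is either the identity or a single map $g_{x,n}$. By Lemma 4(b), $K_i$ is RN.

**$K$ is not WRN.** Otherwise, by Lemma 1, there is a weakly precompact set $H\subset C(K)$ with dense span. For $y$ with $\ell(y)\in\{0,1\}$, let $\nu_{y,j}$ be the measure $\lambda_{j,0}-\lambda_{j,1}$ placed on $M_y$. It has density $2(-1)^{t(j)}$ with respect to $\lambda$. By Lemma 2, $|\nu_{y,j}|_H\to0$ as $j\to\infty$. So for $i\in\{0,1\}$ and $m\ge1$, the sets
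$$A(i,m,k)=\{y:\ \ell(y)=i,\ |\nu_{y,j}|_H\le8^{-m}\text{ for all }j\ge k\}$$
increase with $k$, and their union is $\ell^{-1}(i)$.

We claim that $\lambda(A(i,m,k)')\to1$ as $k\to\infty$. If not, some closed set $F$ of positive measure is disjoint from all the sets $A(i,m,k)'$. By (G), $F\cap\ell^{-1}(i)$ is uncountable. So some $F\cap A(i,m,k)$ is infinite and has an accumulation point in $F$, a contradiction.

Choose $h\in\mathbb N^{\mathbb N}$ with $\lambda(A(i,m,h(m))')>1-8^{-m}$ for both $i$ and all $m\ge1$. Then the closed set
$$F=\bigcap_{i,m}A(i,m,h(m))'$$
has positive measure, so it is uncountable. Apply (G) to $F$, the label $h$, and the sets $Y_n=A(a_n\bmod2,\,m_n,\,h(m_n))$. We obtain $x$ with $\ell(x)=h$, $N_x=\mathbb N$, and $x[n]\in Y_n$ for all $n$.

Fix $(m,a)$, and let $n\to\infty$ through the indices with $(m_n,a_n)=(m,a)$. By (2) and dominated convergence,
$$\nu_{x[n],h(m)}\to\delta_{(x,\,a4^{-m})}-\delta_{(x,\,(a+1)4^{-m})}$$
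in the weak\* topology. The limit therefore has $|\cdot|_H$-norm at most $8^{-m}$. Summing over $a$ gives
$$|\delta_{(x,0)}-\delta_{(x,1)}|_H\le4^m8^{-m}=2^{-m}$$
for every $m\ge1$. This is impossible, since $|\cdot|_H$ is a norm.

**The convex hull.** In the locally convex space $(C(K)^*,w^*)\times\mathbb R$, consider
$$L=\{(\delta_e,0):e\in K_0\}\cup\{(\delta_e,1):e\in K_1\}.$$
This is the topological sum of $K_0$ and $K_1$, so it is RN. Its closed convex hull lies in $P(K)\times[0,1]$, so it is compact.

Since $\infty\in K_0\cap K_1$, for every $e\in K$ the point
$$\big(\tfrac12(\delta_e+\delta_\infty),\ \tfrac12\big)$$
is the midpoint of two points of $L$. These points form a homeomorphic copy of $K$. Closed subspaces of WRN compacta are WRN, so the closed convex hull of $L$ is not WRN. ∎
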